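\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}

\title{Periodic GGS-groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct periodic GGS-groups of exponential word growth on regular rooted trees of every sufficiently large composite degree. Thus a periodic group generated by a bounded automaton need not have subexponential growth. On trees of large prime degree, we show that most periodic multi-GGS-groups of large rank grow exponentially, and we find periodic GGS-groups whose growth exceeds $\exp(R^\alpha)$ for every $\alpha<1$.
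\end{abstract}

\maketitle

\section{Introduction}

Periodic groups acting on rooted trees have been a principal source of groups of intermediate growth ever since Grigorchuk~\cite{Gri84} solved Milnor's problem. Among the simplest to define are the Grigorchuk--Gupta--Sidki-groups (`GGS-groups'), which include the Gupta--Sidki $p$-groups~\cite{GS83}. A GGS-group acts on the $m$-regular rooted tree and is generated by a rooted automorphism and a directed one, the latter being given by a tuple $\ee\in(\Z/m\Z)^{m-1}$. For prime degree, much of its structure has been expressed in terms of $\ee$: this includes periodicity~\cite{Vov00}, the orders of the congruence quotients~\cite{FZ14} and, by work of Petschick~\cite{Pet22}, the derived series.

Word growth has been harder to determine. The Fabrykowski--Gupta group is a GGS-group of intermediate growth, cf.~\cite{FG85,BP09}. Bartholdi and \v Suni\'c~\cite{BS01} and Francoeur~\cite{Fra20} proved intermediate growth for large families of spinal groups, a class that contains the GGS-groups. Periodicity and intermediate growth also occur together in the constructions of~\cite{Nek18,BNZ22}. Some groups generated by bounded automata do have exponential growth, the Basilica group~\cite{GZ02} for instance, but all examples known to us contain elements of infinite order. It is therefore natural to expect that periodic GGS-groups, or even all periodic groups generated by bounded automata, grow subexponentially.

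Our main result shows that this is false.

\begin{theorem}\label{thm:main}
Let $m$ be a sufficiently large composite number, or let $m=p^2$ for a prime $p>2^{15}$. Then there is a periodic GGS-group of exponential growth acting on the $m$-regular tree.
\end{theorem}

The orders of the elements of these groups divide powers of $m$. Hence for every prime $p$ there is a two-generated $p$-group of exponential growth that is generated by a bounded automaton. Being periodic, such a group has no non-abelian free subsemigroup, and by~\cite{BKN10} it is amenable. Periodic groups of exponential growth are known from other constructions, such as free Burnside groups~\cite{Adi79}, wreath products, and the recent simple amenable groups of Zhang~\cite{Zha26}. To our knowledge, none was known among the groups generated by bounded automata.

The same phenomenon occurs in prime degree once a second directed generator is allowed. A \emph{multi-GGS-group of rank $r$} is defined by an $r$-dimensional subspace of $\F_p^{p-1}$ in place of a single tuple. The periodic ones are just-infinite branch $p$-groups, cf.~\cite{AKT16}. For large rank, exponential growth is the typical behaviour.

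\begin{theorem}\label{thm:multi}
Let $p>2^{15}$ be a prime.
\begin{enumerate}
\item There is a periodic multi-GGS-group of rank $2$ on the $p$-regular tree that has exponential growth.
\item Let $7482<r\leq p-2$. Among the $r$-dimensional subspaces of $\F_p^{p-1}$ that define periodic groups, the proportion of those that define groups of exponential growth is at least $1-p^{7482-r}$.
\end{enumerate}
\end{theorem}

In the setting of~\cite{Pet22}, that is, for prime degree and rank one, the same tuples give a lower bound close to exponential. Write $\gamma_G(R)$ for the number of elements of word length at most $R$.

\begin{theorem}\label{thm:prime}
For every prime $p>2^{15}$ there are a periodic GGS-group $G$ on the $p$-regular tree and a constant $C$ such that, for all large $R$,
\[
\gamma_G(R)\geq\exp\bigl(R^{\,1-C/\log\log R}\bigr).
\]
In particular, $\log\log\gamma_G(R)/\log R$ tends to $1$.
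\end{theorem}

It is instructive to compare this with the first Grigorchuk group, for which Erschler and Zheng~\cite{EZ20} showed that the same ratio tends to $0.7674\ldots$. The classical proof of subexponential growth shows that passing to the sections on some level reduces the total length by a fixed factor. Such an estimate implies $\gamma_G(R)\leq\exp(R^\alpha)$ for some $\alpha<1$ and all large $R$, cf.~\cite[Chapter~10]{BGS03}. So no estimate of this kind holds for the groups of Theorem~\ref{thm:prime}. We do not decide here whether their growth is exponential, and we have not tried to optimise the numerical constants.

Finally, the constant tuples, which are excluded in~\cite{Pet22} and define non-periodic groups, can be treated by a short argument that we have not found in the literature. For $m=3$ the following concerns the group $\overline\Gamma$ of Bartholdi and Grigorchuk~\cite{BG02}.

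\begin{proposition}\label{prop:constant}
For $m\geq3$, the GGS-group defined by $(1,\dots,1)$ contains a free semigroup of rank $m-1$. In particular, it has exponential growth.
\end{proposition}

All three theorems rest on one construction. We find a set $S$ of $d=87$ vertices of the first level, and a way to interleave $d$ copies of a word, such that the interleaved word has the original one as its section at every vertex of $S$. Iterating, we obtain words of length $O(d^k)$ whose letters are carried to $d^k$ different vertices of level $k$. In the terminology of Bartholdi and Erschler~\cite{BE12}, these words have inverted orbits of linear size. As in their work on permutational wreath products, exponential growth follows if each letter can also carry one independent bit. The construction prescribes only $7482$ entries of the defining tuple, and the remaining entries are free to make the group periodic.

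Section~\ref{sec:prelim} fixes notation and introduces the tuples we use. Section~\ref{sec:exp} contains the interleaving construction, Lemma~\ref{lem:interleave}, and the results on exponential growth. In Section~\ref{sec:prime} we prove Theorem~\ref{thm:prime} by combining the construction with a random walk argument.

\section{On GGS-groups and their defining tuples}\label{sec:prelim}

We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$. Logarithms are natural unless a base is indicated. The growth function of a finitely generated group satisfies $\gamma(R+R')\leq\gamma(R)\gamma(R')$ for all non-negative integers $R,R'$. Hence $\lim\gamma(R)^{1/R}$ exists, and the group has \emph{exponential growth} if this limit exceeds $1$. This does not depend on the finite generating set.

\subsection{Automorphisms of regular rooted trees}
Fix $m\geq3$ and put $X=\Z/m\Z$. The vertices of the $m$-regular rooted tree $X^*$ are the finite words over $X$. Automorphisms act on the right. The \emph{section} $g|_v$ of $g\in\Aut(X^*)$ at $v$ is defined by $(vw)^g=v^gw^{g|_v}$, and it satisfies
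\begin{equation}\label{eq:chain}
(gh)|_v=g|_v\,h|_{v^g}.
\end{equation}
An element of the first level stabiliser $\Stab(1)$ is determined by its sections at the vertices $x\in X$, and each map $g\mapsto g|_x$ is a homomorphism on $\Stab(1)$.

Let $a$ be the automorphism that adds $1$ to the first letter of a word. For a tuple $\ee=(\ee_x)_{x\in X\smallsetminus\{0\}}\in X^{m-1}$, define $b_\ee\in\Stab(1)$ by
\[
b_\ee|_0=b_\ee,\qquad b_\ee|_x=a^{\ee_x}\quad\text{for }x\neq0.
\]
The map $\ee\mapsto b_\ee$ is an injective homomorphism. For a subgroup $E\leq X^{m-1}$ put
\[
G_E=\langle a,\ b_\ee\mid\ee\in E\rangle.
\]
If $E$ is generated by a single tuple $\ee$ whose entries generate $X$, then $G_E$ is the \emph{GGS-group defined by $\ee$}. If $m$ is prime and $\dim E=r\geq1$, then $G_E$ is a \emph{multi-GGS-group of rank $r$}. The powers of $a$ and the elements $b_\ee$ form a finite set that is closed under taking sections, and each of them has at most $m$ non-trivial sections on any level. Thus $G_E$ is generated by a bounded automaton.

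For $y\in X$ write $b(\ee,y)=b_\ee^{\,a^y}$. This element has section $b_\ee$ at $y$ and section $a^{\ee_{x-y}}$ at every $x\neq y$.

\begin{lemma}\label{lem:sections}
Let $g=b(\ee^{(1)},y_1)\cdots b(\ee^{(N)},y_N)$ and $x\in X$. Put
\[
A_t=\sum_{s\leq t,\ y_s\neq x}\ee^{(s)}_{x-y_s}.
\]
Then, with the factors in increasing order of $t$,
\[
g|_x=\Bigl(\prod_{t:\,y_t=x}b(\ee^{(t)},-A_t)\Bigr)a^{A_N}.
\]
\end{lemma}

\begin{proof}
Multiply the sections of the factors and move the powers of $a$ to the right, using $a^Ab_\ee=b(\ee,-A)a^A$.
\end{proof}

\subsection{Periodicity}
Call a tuple $\ee$ \emph{balanced} if $\sum_{x\in D\smallsetminus\{0\}}\ee_x=0$ for every subgroup $D\leq X$. The balanced tuples form a subgroup of $X^{m-1}$. The next lemma is proved by the argument of Gupta and Sidki~\cite{GS83}; see also~\cite{Vov00}. We include the proof to cover arbitrary $m$.

\begin{lemma}\label{lem:periodic}
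If $E$ consists of balanced tuples, then the order of every element of $G_E$ divides a power of $m$.
\end{lemma}

\begin{proof}
Every element can be written as
\[
g=b(\ee^{(1)},y_1)\cdots b(\ee^{(N)},y_N)\,a^j
\]
with $\ee^{(t)}\in E$ and $j\in X$. We use induction on $N$, the case $N=0$ being clear.

Let $j=0$. If all $y_t$ are equal, then $g$ is conjugate to some $b_\ee$, and $g^m=1$. Otherwise Lemma~\ref{lem:sections} writes every first level section of $g$ with fewer than $N$ directed factors, and the inductive hypothesis applies.

Let $j\neq0$ and $D=\langle j\rangle$. Then $g^{|D|}$ is a product, in some order, of the elements $b(\ee^{(t)},y_t+\delta)$ with $1\leq t\leq N$ and $\delta\in D$. Its section at $x$ has one directed factor for each $t$ with $y_t\in x+D$. If there are fewer than $N$ of these, the inductive hypothesis applies. If there are $N$, the final exponent of $a$ in Lemma~\ref{lem:sections} is $\sum_t\sum_{\delta\in D\smallsetminus\{0\}}\ee^{(t)}_\delta=0$, and the case $j=0$ applies. Thus the order of $g^{|D|}$ divides a power of $m$, and so does the order of $g$.
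\end{proof}

For prime $m$ the converse also holds: the GGS-group defined by $\ee$ is periodic only if $\sum_x\ee_x=0$, see~\cite{Vov00}. Hence a multi-GGS-group $G_E$ is periodic if and only if $E$ consists of balanced tuples.

\subsection{Adapted tuples}\label{sec:adapted}
Put $d=87$ and
\[
S=\{178i+\rho_i\mid 0\leq i\leq86\}\subseteq\{0,1,\dots,2^{14}-1\},
\]
where $\rho_i\in\{0,\dots,88\}$ is the residue of $i^2$ modulo $89$. Then $0\in S$ and $|S|=d$. This is the Sidon set of Erd\H os and Tur\'an~\cite{ET41}: the $87\cdot86=7482$ differences $x-y$ of distinct elements $x,y\in S$ are pairwise distinct. Indeed, if the pairs of indices $(i,j)$ and $(k,l)$ give the same non-zero difference, then $i-j=k-l\neq0$ and $i^2-j^2\equiv k^2-l^2\pmod{89}$, so that $(i,j)=(k,l)$. The differences remain distinct and non-zero modulo any $n\geq2^{15}$.

Partition $S$ arbitrarily into three sets $Q_r$, $r\in\Z/3\Z$, of size $29$, and name the elements of $Q_r$ as
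\[
x^+_{r,0},\dots,x^+_{r,13},\qquad x^-_{r,0},\dots,x^-_{r,13},\qquad x^\circ_r.
\]
For $x\in Q_r$ and $y\in S$ define the integer
\[
\kappa(x,y)=\begin{cases}
2^j&\text{if }y=x^+_{r-1,j}\text{ or }y=x^-_{r+1,j},\\
1-2^{14}&\text{if }y=x^\circ_{r-1}\text{ or }y=x^\circ_{r+1},\\
0&\text{otherwise.}
\end{cases}
\]
For $P\subseteq S$ put $\kappa(x,P)=\sum_{y\in P}\kappa(x,y)$. By construction,
\begin{equation}\label{eq:kappa}
\begin{aligned}
\kappa(x,y)&=0&&\text{if $x$ and $y$ lie in the same set $Q_r$,}\\
\kappa(x,Q_r)&=0&&\text{for all $x\in S$ and all $r$.}
\end{aligned}
\end{equation}

\begin{definition}
Fix a factorisation $m=qn$ with $q\geq1$ and $n\geq2^{15}$. A tuple $\ee\in X^{m-1}$ is \emph{adapted} if
\[
\ee_{q(x-y)}=-q\,\kappa(x,y)\qquad\text{for all distinct }x,y\in S.
\]
\end{definition}

Let $\Delta\subseteq X\smallsetminus\{0\}$ be the set of the coordinates $q(x-y)$ occurring here. These are pairwise distinct, so $|\Delta|=7482$ and adapted tuples exist. Their entries outside $\Delta$ are arbitrary.

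\section{Exponential growth}\label{sec:exp}

We begin with the interleaving construction. It lists the sets $Q_r$ cyclically, each time in two parts. While one set is only partly listed, the elements already listed record the binary digits needed by the other two sets. Once it is completely listed, its contribution vanishes by~\eqref{eq:kappa}.

\begin{lemma}[Interleaving lemma]\label{lem:interleave}
Let $Y=(y_1,\dots,y_M)$ be a sequence in $S$ with $y_1=y_M=0$. There is a sequence $Y^*=(x_1,\dots,x_{dM})$ in which every element of $S$ occurs exactly $M$ times, with the following property: if $x_t$ is the $l$\textsuperscript{th} occurrence of $x$, then
\[
\sum_{s<t}\kappa(x,x_s)=y_l.
\]
\end{lemma}

\begin{proof}
Put $N=3M$ and $z_i=y_{\lceil i/3\rceil}$ for $1\leq i\leq N$, and put $z_0=z_{N+1}=0$. We read the index $i$ modulo $3$ in $Q_i$ and in $x^\pm_{i,j}$. For $z\in S$ let $B(z)\subseteq\{0,\dots,13\}$ be given by $z=\sum_{j\in B(z)}2^j$. For $1\leq i\leq N$ set
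\[
P_i=\{x^+_{i,j}\mid j\in B(z_{i+1})\}\cup\{x^-_{i,j}\mid j\in B(z_{i-1})\},
\qquad \overline P_i=Q_i\smallsetminus P_i.
\]
For $x\in Q_i$, the definition of $\kappa$ gives
\begin{equation}\label{eq:read}
\kappa(x,P_{i-1})=z_i\quad\text{if }i>1,\qquad
\kappa(x,P_{i+1})=z_i\quad\text{if }i<N.
\end{equation}
Form $Y^*$ by listing the blocks
\[
P_1,\quad P_2,\overline P_1,\quad P_3,\overline P_2,\quad\dots,\quad P_N,\overline P_{N-1},\quad\overline P_N
\]
in this order, with any order inside each block. An element $x\in Q_r$ occurs once in $P_i\cup\overline P_i$ for each $i\equiv r\pmod3$, and nowhere else. Since $\overline P_i$ precedes $P_{i+3}$, this is its $\lceil i/3\rceil$\textsuperscript{th} occurrence. We must show that the corresponding sum equals $z_i$. By~\eqref{eq:kappa}, elements of the same block as $x$ contribute nothing, and neither does a complete pair $P_h,\overline P_h$.

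Suppose that the occurrence lies in $P_i$. If $i>1$, the earlier blocks are the complete pairs with $h\leq i-2$, together with $P_{i-1}$. The sum is $z_i$ by~\eqref{eq:read}. If $i=1$, the sum is $0=z_1$.

Suppose that it lies in $\overline P_i$. If $i<N$, the earlier blocks are the complete pairs with $h\leq i-1$, together with $P_i$ and $P_{i+1}$. As $\kappa(x,P_i)=0$, the sum is $z_i$ by~\eqref{eq:read}. If $i=N$, the block $P_{i+1}$ is absent and the sum is $0=z_N$.
\end{proof}

In the next two propositions, $m=qn$ with $n\geq2^{15}$.

\begin{proposition}\label{prop:lift}
Let $Y$ and $Y^*$ be as in Lemma~\ref{lem:interleave}, let $\ee^{(1)},\dots,\ee^{(dM)}$ be any adapted tuples, and put
\[
g=b(\ee^{(1)},qx_1)\cdots b(\ee^{(dM)},qx_{dM}).
\]
If $x\in S$ occurs in $Y^*$ at the places $t_1<\dots<t_M$, then
\[
g|_{qx}=b(\ee^{(t_1)},qy_1)\cdots b(\ee^{(t_M)},qy_M).
\]
\end{proposition}

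\begin{proof}
Apply Lemma~\ref{lem:sections} at the vertex $qx$. Since the tuples are adapted and $\kappa(x,x)=0$, we have $A_t=-q\sum_{s\leq t}\kappa(x,x_s)$. Hence $A_{t_l}=-qy_l$ by Lemma~\ref{lem:interleave}, and $A_{dM}=-qM\kappa(x,S)=0$ by~\eqref{eq:kappa}.
\end{proof}

\begin{proposition}\label{prop:criterion}
If $E\leq X^{m-1}$ contains two distinct adapted tuples, then $G_E$ has exponential growth.
\end{proposition}

\begin{proof}
Let $\ee\neq\ff$ be adapted tuples in $E$. Define sequences in $S$ by $Y_0=(0)$ and $Y_{k+1}=(0,Y_k^*,0)$. Their lengths satisfy $M_{k+1}=dM_k+2$, so $M_k\leq2d^k$. Writing $Y_k=(y_1,\dots,y_{M_k})$, put
\[
W_k=\bigl\{b(\ee^{(1)},qy_1)\cdots b(\ee^{(M_k)},qy_{M_k})\bigm|\ee^{(1)},\dots,\ee^{(M_k)}\in\{\ee,\ff\}\bigr\}\subseteq G_E.
\]
Then $W_0=\{b_\ee,b_\ff\}$ has two elements.

In the products defining $W_{k+1}$, fix the first and the last factor, and let $g$ be the product of the others. By Proposition~\ref{prop:lift}, the section $g|_{qx}$ for $x\in S$ depends only on the tuples chosen at the occurrences of $x$ in $Y_k^*$, and it can be made equal to any element of $W_k$. For different $x$ these choices are made at disjoint sets of places. Hence $|W_{k+1}|\geq|W_k|^d$, and so $|W_k|\geq2^{d^k}$.

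Take a finite generating set of $G_E$ that contains all $b(\ee,y)$ and $b(\ff,y)$. Then $\gamma(2d^k)\geq2^{d^k}$ for all $k$, so $\lim\gamma(R)^{1/R}\geq\sqrt2$.
\end{proof}

It remains to choose the free entries.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q$ be the least prime divisor of $m$ and $n=m/q$. Then $n\geq\sqrt m$, so we may assume $n\geq2^{15}$. We claim that for every $\delta\in\Delta$ the subgroup $\langle\delta\rangle\leq X$ has a generator outside $\Delta$. If $m=p^2$, this subgroup has $p-1>|\Delta|$ generators. In general, the element $\delta=q(x-y)$ has order $n/\gcd(n,x-y)>2^{-14}\sqrt m$. Since Euler's function tends to infinity, $\langle\delta\rangle$ has more than $|\Delta|$ generators when $m$ is large. This proves the claim.

Define $\ee$ on $\Delta$ so that it is adapted. For each subgroup $D$ of the form $\langle\delta\rangle$ with $\delta\in\Delta$, choose one generator of $D$ outside $\Delta$. Give $\ee$ at this generator the value $-\sum\ee_{\delta'}$, the sum being taken over those $\delta'\in\Delta$ that generate $D$. All coordinates used so far lie in $qX$. Put $\ee_1=1$ and $\ee_{-1}=-1$, and let all remaining entries be zero.

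For every non-trivial subgroup of $X$, the entries of $\ee$ at its generators sum to zero. Each set $D\smallsetminus\{0\}$ is the disjoint union of the sets of generators of the non-trivial subgroups of $D$, so $\ee$ is balanced. As $\ee_1=1$, it defines a GGS-group $G$, and $G$ is periodic by Lemma~\ref{lem:periodic}.

The entries of $\ee$ on $\Delta$ are multiples of $q$, so $(1+n)\ee$ is adapted as well. It differs from $\ee$ at the coordinate $1$, because $n\not\equiv0\pmod m$. By Proposition~\ref{prop:criterion}, the group $G$ has exponential growth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Take $q=1$ and $m=n=p$. The balanced tuples form the hyperplane $V=\{\ee\mid\sum_x\ee_x=0\}$, of dimension $p-2>|\Delta|$. The restriction map $\pi\colon V\to\F_p^\Delta$ is surjective, since there is a coordinate outside $\Delta$, and its kernel is non-trivial. Hence $V$ contains two distinct adapted tuples. They are linearly independent, since they have the same non-zero restriction to $\Delta$. The first assertion follows from Lemma~\ref{lem:periodic} and Proposition~\ref{prop:criterion}.

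Now let $E\leq V$ have dimension $r>|\Delta|$. If $\pi(E)=\F_p^\Delta$, then $E$ contains at least $p$ adapted tuples, and $G_E$ has exponential growth. Otherwise $E$ lies in the preimage of one of the fewer than $p^{|\Delta|}$ hyperplanes of $\F_p^\Delta$. The proportion of the $r$-dimensional subspaces of $V$ that lie in a given hyperplane of $V$ is
\[
\frac{p^{p-2-r}-1}{p^{p-2}-1}\leq p^{-r}.
\]
The second assertion follows.
\end{proof}

The constant tuple needs none of the above. We follow the pattern of the proof for the Basilica group in~\cite{GZ02}.

\begin{proof}[Proof of Proposition~\ref{prop:constant}]
Let $b=b_{(1,\dots,1)}$ and put $s_j=b^ja^{-j}$ for $j\in X\smallsetminus\{0\}$. Then $s_j$ sends $x\in X$ to $x-j$, and
\[
s_j|_x=\begin{cases}a^x\,s_j\,a^{-(x-j)}&\text{if }x=0,\\ a^x\,a^{-(x-j)}&\text{if }x\neq0.\end{cases}
\]
For a positive word $w=s_{j_1}\cdots s_{j_N}$, let $w_x$ be the subword formed by the letters $s_{j_t}$ with $j_1+\dots+j_{t-1}=x$. By~\eqref{eq:chain}, we have $w|_x=a^xw_xa^{-x^w}$.

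The words $w_x$ determine the word $w$: once $j_1,\dots,j_{t-1}$ are known, the next letter is the first unused letter of $w_{j_1+\dots+j_{t-1}}$. If $N\geq2$, the first two letters go to different subwords, so every $w_x$ is shorter than $w$.

Suppose that distinct positive words $w,w'$ represent the same element, and choose them with the larger length $N$ minimal. Then $N\geq2$, since $1,s_1,\dots,s_{m-1}$ act differently on $X$. For each $x$, the words $w_x$ and $w'_x$ represent the same element and have length less than $N$, so they are identical. Thus $w$ and $w'$ are identical, a contradiction.
\end{proof}

\section{GGS-groups of prime degree}\label{sec:prime}

Throughout this section $m=n=p>2^{15}$ is prime and $q=1$. We fix a balanced adapted tuple $\ee$, which exists by the proof of Theorem~\ref{thm:multi}, and let $G$ be the periodic GGS-group that it defines. Write $b=b_\ee$ and $b_y=b(\ee,y)$. Let $|\cdot|$ and $\gamma$ be the word length and the growth function for the generating set $\langle a\rangle\cup\langle b\rangle$. We regard $S$ as a subset of $X$.

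No other multiple of $\ee$ is adapted, so Proposition~\ref{prop:criterion} does not apply. Instead we record information in the germs of a random product. This method is due to Erschler~\cite{Ers04} and was developed for periodic groups by Erschler and Zheng~\cite{EZ20}. From the latter we also take the idea of spreading the singular points of long jumps over deeper levels. We use a version with finitely many steps, which needs only one estimate of a Green function.

\subsection{Germs and jumps}
Let $\Omega$ be the set of infinite words over $X$ with finitely many non-zero letters, and put $o=0^\infty$. Both $a$ and $b$ change at most one letter of a word, so $G$ acts on $\Omega$. For $g\in G$ and $\xi\in\Omega$, the sections of $g$ at all sufficiently long prefixes of $\xi$ equal one and the same power $b^{\beta(g,\xi)}$, with $\beta(g,\xi)\in\F_p$. This is clear for $a$ and $b$. It follows in general from~\eqref{eq:chain}, which also gives
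\begin{equation}\label{eq:cocycle}
\beta(gh,\xi)=\beta(g,\xi)+\beta(h,\xi^g).
\end{equation}
Put $\Sing(g)=\{\xi\in\Omega\mid\beta(g,\xi)\neq0\}$. For example, $\Sing(b)=\{o\}$.

\begin{lemma}\label{lem:jumps}
There is an integer $C_0\geq2$ with the following property. For all $L\geq1$, $k\geq0$, $z\in S$ and $u\in S^L$ there are elements $g_{k,r,z,u}\in G$, $r\in\Z/3\Z$, such that
\begin{enumerate}
\item $|g_{k,r,z,u}|\leq C_0^Ld^k$;
\item for every $v\in S^k$ there is an $r$ such that $g_{k,r,z,u}$ maps $v0^\infty$ to $vz0^\infty$;
\item $\Sing(g_{k,r,z,u}^{\pm1})\subseteq\{vu0^\infty\mid v\in S^k\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H=\langle b_y\mid y\in S\rangle$. Since $b^p=1$, every $h\in H$ is a positive word in these generators. Let $\|h\|$ be the least length of such a word. Then $|h|\leq3\|h\|$ and $\|h^{-1}\|\leq p\|h\|$.

\emph{Step 1: copying an element.} Take a shortest positive word for $h\in H$ and add $b_0^p$ at both ends. Proposition~\ref{prop:lift} gives $h^*\in H$ with $\|h^*\|\leq d(\|h\|+2p)$ and $h^*|_x=h$ for all $x\in S$. Like every element of $H$, it has a power of $a$ as its section at each $x\in X\smallsetminus S$. Put $h^{[0]}=h$ and $h^{[k+1]}=(h^{[k]})^*$. Then $h^{[k]}$ fixes every $v\in S^k$ and has section $h$ there, while its other sections on level $k$ are powers of $a$. Moreover,
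\begin{equation}\label{eq:copy}
\|h^{[k]}\|\leq d^k(\|h\|+4p).
\end{equation}

\emph{Step 2: moving the singular point.} For $y\in X$ let $\iota_y(g)\in\Stab(1)$ have section $g$ at $y$ and trivial sections at the other vertices of the first level. Abbreviate $y_r=x^+_{r,0}$. Since $\kappa(y_r,y_{r-1})=1$ and $\kappa(y_{r-1},y_r)=0$, we have
\[
[b_{y_r},b_{y_{r-1}}]=\iota_{y_r}([b,a^{-1}]).
\]
The sections of $H$ at $y_r$ include $b$ and $a^{-1}$, so they form the whole of $G$. Conjugating by $H$, we obtain $\iota_{y_r}(G')\leq H'$. Conjugating by powers of $a$, we obtain $\iota_y(G')\leq G'$ for all $y\in X$. The subgroup $G'$ has finite index in $G$, so it is finitely generated and its word length is comparable with $|\cdot|$. Hence there is a constant $C_1$ such that
\[
|\iota_y(g)|\leq C_1|g|\quad\text{and}\quad\|\iota_{y_r}(g)\|\leq C_1|g|\qquad\text{for all }g\in G'.
\]
For words $w$ over $S$, define $t_w\in bG'$ recursively by
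\[
t_\varnothing=b,\qquad t_{yw}=b_y\,\iota_y(b^{-1}t_w).
\]
Then $t_{yw}\in\Stab(1)$ has section $t_w$ at $y$ and section $a^{\ee_{x-y}}$ at each $x\neq y$. By induction, $t_w$ fixes $w0^\infty$ and $\Sing(t_w)=\{w0^\infty\}$. By~\eqref{eq:cocycle}, no power of $t_w$ has any other singular point. We have $|t_{yw}|\leq3+C_1(1+|t_w|)$, and $t_{y_rw}$ lies in $H$ with $\|t_{y_rw}\|\leq1+C_1(1+|t_w|)$. So there is a constant $C_2$ with $\|t_{y_ru}\|\leq C_2^L$ for all $L\geq1$ and $u\in S^L$.

\emph{Step 3.} Put $g_{0,r,z,u}=a^z$, and for $k\geq1$ put
\[
g_{k,r,z,u}=\bigl(t_{y_ru}^{-z}\bigr)^{[k-1]}.
\]
All three assertions are clear for $k=0$, so let $k\geq1$. The first follows from~\eqref{eq:copy} and $\|t_{y_ru}^{-z}\|\leq p^2C_2^L$. For the second, choose $r$ such that the last letter $x$ of $v$ lies in $Q_{r+1}$. Then $\ee_{x-y_r}=-1$, so $g_{k,r,z,u}$ fixes $v$ and has section $a^z$ there. Finally, by Steps 1 and 2, all singular points of $g_{k,r,z,u}^{\pm1}$ have the form $v'y_ru0^\infty$ with $v'\in S^{k-1}$.
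\end{proof}

\subsection{A random walk}
Fix integers $J,L\geq1$, and put
\[
K=JL,\qquad \Lambda=200K^3,\qquad c_k=\Lambda^{3^{\lfloor k/L\rfloor}}\ \ (k\geq0),\qquad\lambda=c_Kd^{-K}.
\]
The sequence $(c_k)$ is non-decreasing, and $c_{k+L}=c_k^3$. We use two kinds of weighted \emph{moves}:
\begin{itemize}
\item the \emph{switches} $b^\varepsilon$ for $\varepsilon\in\F_p$, each of weight $1/p$;
\item the \emph{jumps} $g_{k,r,z,u}^{\pm1}$ for $0\leq k<K$, $r\in\Z/3\Z$, $z\in S$ and $u\in S^L$, each of weight $c_kd^{-k-1-L}$.
\end{itemize}
Moves with different labels count as different, even if they agree in $G$. The jumps with a given $k$ have total weight $6c_kd^{-k}$. Write $\omega(g)$ for the weight of a move $g$, and $W\geq1$ for the sum of all weights. Let $N=\lfloor W/\lambda\rfloor$, and let $h_1,\dots,h_N$ be independent random moves with distribution $\omega/W$.

\begin{lemma}\label{lem:avoid}
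The probability that $o^{h_1\cdots h_j}\in\Sing(h_{j+1})$ for some $0\leq j<N$ is at most $1/2$.
\end{lemma}

\begin{proof}
Let $T$ be the transition operator on the real space $\ell^2(\Omega)$, given by $Tf(\xi)=W^{-1}\sum_g\omega(g)f(\xi^g)$. It has norm at most $1$, and it is self-adjoint because the weights are invariant under inversion. Hence $T^j\delta_o(\xi)$ is the probability that the walk started at $o$ is at $\xi$ after $j$ steps. Consider the Green function
\[
\varphi=\bigl(\lambda+W(1-T)\bigr)^{-1}\delta_o=\frac1W\sum_{j\geq0}\Bigl(1+\frac\lambda W\Bigr)^{-j-1}T^j\delta_o.
\]
Since $(1+\lambda/W)^N\leq3$, we have
\begin{equation}\label{eq:green}
\sum_{j<N}T^j\delta_o(\xi)\leq3W\varphi(\xi)\qquad\text{for all }\xi\in\Omega.
\end{equation}
Taking the inner product of $(\lambda+W(1-T))\varphi=\delta_o$ with $\varphi$ gives
\begin{equation}\label{eq:energy}
\varphi(o)=\lambda\sum_\xi\varphi(\xi)^2+\frac12\sum_g\omega(g)\sum_\xi\bigl(\varphi(\xi)-\varphi(\xi^g)\bigr)^2.
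\end{equation}

Let $\varphi_k=d^{-k}\sum_{v\in S^k}\varphi(v0^\infty)$, so that $\varphi_0=\varphi(o)$. Fix $k<K$ and keep in~\eqref{eq:energy} only the jumps with this $k$. A jump and its inverse contribute equally, and there are $d^L$ choices of $u$. By Lemma~\ref{lem:jumps}(2) and the Cauchy--Schwarz inequality,
\[
\varphi_0\geq c_kd^{-k-1}\sum_{v\in S^k}\sum_{z\in S}\bigl(\varphi(v0^\infty)-\varphi(vz0^\infty)\bigr)^2\geq c_k(\varphi_k-\varphi_{k+1})^2.
\]
For $K\leq k<K+L$, the first term of~\eqref{eq:energy} similarly gives
\[
\varphi_0\geq\lambda d^k\varphi_k^2\geq c_K\varphi_k^2=c_k\varphi_k^2.
\]
For $k<K$ we write $\varphi_k=\varphi_K+\sum_{i=k}^{K-1}(\varphi_i-\varphi_{i+1})$, a sum of at most $2K$ terms. In both ranges we conclude that
\begin{equation}\label{eq:mean}
\varphi_k\leq2Kc_k^{-1/2}\varphi_0^{1/2}\qquad(0\leq k<K+L).
\end{equation}
The case $k=0$ yields $\varphi_0\leq4K^2/\Lambda$. Substituting this into~\eqref{eq:mean}, we obtain for $0\leq k<K$
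\[
c_k\varphi_{k+L}\leq c_k\cdot2Kc_k^{-3/2}\cdot2K\Lambda^{-1/2}\leq4K^2/\Lambda.
\]
The move $h_{j+1}$ is independent of $o^{h_1\cdots h_j}$. By~\eqref{eq:green} and Lemma~\ref{lem:jumps}(3), the probability in question is therefore at most
\begin{align*}
3\sum_g\omega(g)\sum_{\xi\in\Sing(g)}\varphi(\xi)
&\leq3\Bigl(\varphi_0+6\sum_{k<K}c_k\varphi_{k+L}\Bigr)\\
&\leq3(1+6K)\frac{4K^2}{\Lambda}\leq\frac{84K^3}{\Lambda}<\frac12.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop:count}
For all integers $J,L\geq1$,
\[
2\log\gamma\bigl(C_0^Ld^{JL}\bigr)\geq d^{JL}\bigl(200(JL)^3\bigr)^{-3^J}-3.
\]
\end{proposition}

\begin{proof}
We bound the Shannon entropy $\Ent(Z)$ of $Z=h_1\cdots h_N\in G$ from both sides.

Let $\sigma_t=h_t$ if $h_t$ is a jump, and $\sigma_t=\ast$ if it is a switch. Given $\sigma=(\sigma_1,\dots,\sigma_N)$, the exponents of the switches are independent and uniform in $\F_p$. The expected number of switches is $N/W$, so
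\[
\Ent(h_1,\dots,h_N\mid\sigma)=\frac NW\log p.
\]
Put $\eta_t=\beta(h_{t+1}\cdots h_N,o)$ if $\sigma_t=\ast$, and $\eta_t=0$ otherwise. The moves after time $t$ are independent of $\sigma_t$. By~\eqref{eq:cocycle} and Lemma~\ref{lem:avoid}, the conditional probability of $\eta_t\neq0$ given $\sigma_t=\ast$ is at most $1/2$. Hence
\[
\Ent(\eta_t\mid\sigma_t)\leq\frac1W\Bigl(\log2+\frac12\log p\Bigr).
\]

The data $Z$, $\sigma$ and $\eta_1,\dots,\eta_N$ determine all the moves. Indeed, suppose that $h_1,\dots,h_{t-1}$ are known and that $h_t=b^\varepsilon$ is a switch. Let $\xi$ be the preimage of $o$ under $h_1\cdots h_{t-1}$. Since $b$ fixes $o$, equation~\eqref{eq:cocycle} gives
\[
\beta(Z,\xi)=\beta(h_1\cdots h_{t-1},\xi)+\varepsilon+\eta_t,
\]
which determines $\varepsilon$. It follows that
\[
\Ent(h_1,\dots,h_N\mid\sigma)\leq\Ent(Z)+\sum_t\Ent(\eta_t\mid\sigma_t),
\]
and so
\begin{equation}\label{eq:lower}
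\Ent(Z)\geq\frac NW\Bigl(\frac12\log p-\log2\Bigr)\geq\frac NW\geq\frac1\lambda-1.
\end{equation}

For the upper bound put $R_0=C_0^Ld^K$. By Lemma~\ref{lem:jumps}(1), and since $c_K=c_{K-1}^3\geq7Kc_{K-1}$, the expected value of $|Z|$ is at most
\[
\frac NW\Bigl(1+6C_0^L\sum_{k<K}c_k\Bigr)\leq\frac{d^K}{c_K}\cdot7Kc_{K-1}C_0^L\leq R_0.
\]
Thus $U=\lceil|Z|/R_0\rceil$ is a non-negative integer random variable with mean at most $2$. The geometric distribution maximises entropy for a given mean, so $\Ent(U)\leq3\log3-2\log2<2$. Given $U$, the element $Z$ lies in a set of size at most $\gamma(R_0)^U$. Hence $\Ent(Z)\leq2+2\log\gamma(R_0)$. Together with~\eqref{eq:lower} and $1/\lambda=d^K\Lambda^{-3^J}$, this proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Let $R$ be large, put $\ell=\log R$, and choose
\[
J=\Bigl\lfloor\frac12\log_3\ell\Bigr\rfloor,\qquad L=\Bigl\lfloor\frac{\ell}{J\log d+\log C_0}\Bigr\rfloor.
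\]
Then $C_0^Ld^{JL}\leq R$, and
\[
JL\log d\geq\ell-L\log C_0-(J\log d+\log C_0)=\ell-O(\ell/\log\ell).
\]
Also $3^J\log(200(JL)^3)=O(\sqrt\ell\log\ell)$. Proposition~\ref{prop:count} now gives
\[
\log\log\gamma(R)\geq\ell-O(\ell/\log\ell),
\]
which is the stated bound. Changing the generating set affects only the constant $C$. The last assertion follows because $\gamma$ grows at most exponentially.
\end{proof}

\end{document}
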